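# The fractional Calderón problem for bounded measurable anisotropic conductivities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We decide, in every dimension $n\ge2$, whether exterior measurements for $(-\operatorname{div}A\nabla)^s$ determine a bounded measurable, uniformly elliptic matrix $A$ up to a change of variables. For $n=2$ they do, even with partial data and an unknown potential. For $n\ge3$ they do not: a continuum of pairwise inequivalent conductivities have the same data for every $s\in(0,1)$. These conductivities also have the same classical Cauchy data at every frequency and the same boundary spectral data. Thus uniqueness in Gel'fand's inverse spectral problem for $-\operatorname{div}A\nabla$ also fails for bounded measurable coefficients.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded Lipschitz domain with connected exterior $\Omega_e=\mathbb R^n\setminus\overline\Omega$. Functions are real valued, and $(\cdot,\cdot)$ is the inner product of $L^2(\mathbb R^n,dx)$.

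A *conductivity* is a measurable symmetric matrix function $A$ with $C^{-1}I\le A\le CI$ for some $C$. Let $\mathcal A(\Omega)$ be the set of conductivities equal to $I$ on $\Omega_e$. Let $L_A=-\operatorname{div}A\nabla$ be the self-adjoint operator of the form
$$\mathcal E_A(u,v)=\int A\nabla u\cdot\nabla v\,dx,\qquad u,v\in H^1(\mathbb R^n).$$

Fix $0<s<1$. By the Heinz inequality, $L_A^{s/2}$ has domain $H^s(\mathbb R^n)$ and $\|L_A^{s/2}u\|\asymp\|(-\Delta)^{s/2}u\|$. Hence, for $0\le q\in L^\infty(\Omega)$, the form
$$\mathcal B(u,v)=(L_A^{s/2}u,L_A^{s/2}v)+\int_\Omega quv\,dx$$
is coercive on $\widetilde H^s=\{u\in H^s(\mathbb R^n):u=0\text{ on }\Omega_e\}$. For $f\in C_c^\infty(\Omega_e)$ there is a unique $u_f\in f+\widetilde H^s$ with $\mathcal B(u_f,\cdot)=0$ on $\widetilde H^s$. The exterior Dirichlet-to-Neumann (DN) map is
$$\langle\Lambda^s_{A,q}f,g\rangle=\mathcal B(u_f,g)=(u_f,L_A^sg),\qquad f,g\in C_c^\infty(\Omega_e).$$

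For a change of variables $F$, put
$$F_*A=\frac{DF\,A\,DF^T}{|\det DF|}\circ F^{-1}.$$
Suppose $F$ is bi-Lipschitz, preserves volume, and fixes $\Omega_e$ pointwise. Then $u\mapsto u\circ F^{-1}$ is unitary and intertwines $L_A$ and $L_{F_*A}$. So $(A,q)$ and $(F_*A,q\circ F^{-1})$ have the same DN map. The problem is whether $\Lambda^s_{A,0}$ determines $A\in\mathcal A(\Omega)$ up to a change of variables.

### Previous results

*Regular coefficients.* Ghosh, Salo and Uhlmann [GSU] recovered $q$ for $A=I$, and Ghosh, Lin and Xiao [GLX] did so for known smooth $A$. Ghosh and Uhlmann [GU], and Covi, Ghosh, Rüland and Uhlmann [CGRU], reduced the case $q=0$ to the classical Calderón problem. Lin and Zimmermann [LZ] extended this method to smooth scalar $A$ with a potential. Smooth Riemannian metrics are determined by fractional data on closed manifolds [FGKU] and by exterior data [FGKRSU]. Feizmohammadi, Krupchyk and Uhlmann [FKU] recover a smooth metric together with a potential on any closed connected manifold, and announce a Euclidean version.

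*Bounded measurable coefficients.* The classical problem has a unique solution up to a change of variables in the plane [ALP]. For $n\ge3$ there are scalar counterexamples to the classical problem [O], [CJLT]. These concern zero frequency only, whereas the fractional data contain every frequency (Theorem 3 below). For a different nonlocal model, with kernel $\gamma(x)^{1/2}\gamma(y)^{1/2}|x-y|^{-n-2s}$, Uhlmann and Zimmermann [UZ] proved uniqueness for bounded measurable $\gamma$ in all dimensions.

*Data at all frequencies.* Gel'fand's problem was solved for smooth metrics by Belishev and Kurylev [BK]; see Honda and Lu [HL] for results under Ricci curvature bounds. For rough coefficients, the results of Behrndt and Rohleder [BR] and Ouhabaz [Ou] determine the operator only up to unitary equivalence.

### New results

**Theorem 1.** *Let $n\ge3$. There is a continuum of conductivities in $\mathcal A(\Omega)$, with common ellipticity bounds and equal to $I$ outside a fixed compact subset of $\Omega$, such that any two distinct members $A,A'$ satisfy the following.*

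*(a) $\Lambda^s_{A,0}=\Lambda^s_{A',0}$ for every $s\in(0,1)$.*

*(b) For every $\lambda$, the equations $(L_A+\lambda)u=0$ and $(L_{A'}+\lambda)u=0$ in $\Omega$ have the same Cauchy data on $\partial\Omega$. The two Dirichlet operators in $\Omega$ have the same eigenvalues, and orthonormal eigenbases that coincide near $\partial\Omega$.*

*(c) $\int_\Omega(\det A)^{1/(n-2)}dx\ne\int_\Omega(\det A')^{1/(n-2)}dx$.*

Since $(\det F_*A)\circ F=|\det DF|^{2-n}\det A$, the integral in (c) is invariant under changes of variables. Thus $A'\neq F_*A$ for every bi-Lipschitz homeomorphism $F$ of $\Omega$, whether or not it preserves volume or fixes the boundary. In particular, the unitary equivalence in [Ou] cannot be improved to a change of variables.

Now let $A_j\in\mathcal A(\Omega)$ and $0\le q_j\in L^\infty(\Omega)$, and let $W_1,W_2\subset\Omega_e$ be nonempty open sets. Consider the condition
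$$\langle\Lambda^s_{A_1,q_1}f,g\rangle=\langle\Lambda^s_{A_2,q_2}f,g\rangle\qquad\text{for all }f\in C_c^\infty(W_1),\ g\in C_c^\infty(W_2).\tag{1}$$

**Theorem 2.** *Let $n=2$. Then (1) holds if and only if there is an area-preserving bi-Lipschitz homeomorphism $F$ of $\mathbb R^2$, equal to the identity on $\Omega_e$, with $A_2=F_*A_1$ and $q_1=q_2\circ F$.*

Both theorems use the following description of what the data contain. Write $L_j=L_{A_j}$.

**Theorem 3.** *Let $n\ge2$. Condition (1) implies*
$$((L_1+\lambda)^{-1}f,g)=((L_2+\lambda)^{-1}f,g)\qquad\text{for all }\lambda>0,\ f,g\in L^2(\Omega_e).\tag{2}$$
*Conversely, (2) implies $\Lambda^s_{A_1,0}=\Lambda^s_{A_2,0}$ for all $s\in(0,1)$.*

The examples in Theorem 1 are anisotropic. For $n\geq3$ we make no claim about scalar or continuous conductivities, or about Laplace–Beltrami operators of measurable metrics.

### Method and credits

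The starting point is the scheme of [LZ], which builds on [CGRU]. The data determine the Caffarelli–Silvestre extension of $u_f$ above the exterior, whatever $A$ and $q$ are. Integrating out the extra variable gives a local equation. Duality with an adjoint problem containing $q$ then removes the unknown interior terms.

We run this scheme at every frequency and with no regularity. We work with the heat semigroup, of which the extension is an integral transform. The moment argument in Lemma 4 comes from [GU], [FGKU]. Its combination with transposition and an ODE in time appears, for smooth closed manifolds, in [FKU]. Theorem 2 then follows from [ALP] and a two-frequency argument in the spirit of Nachman [N].

The main new ingredient is the construction in Section 4. By Theorem 3, a counterexample must hide something from the exterior at all frequencies at once. We build a unitary involution that commutes with $L_A$, is the identity outside a ball, and acts as a reflection on a Cantor set of dimension greater than two. This is a form of transplantation [B].

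The construction combines a cascade of shrinking scales, as in counterexamples to unique continuation [Mi], [Fi], with Depauw's rotation of squares [D]. The zero-frequency examples [O], [CJLT] prompted the last step, a Liouville transformation by the potential of a measure on a self-similar set.

## 2. Proof of Theorem 3

**Lemma 4.** *Let $O\subset\Omega_e$ be open, and let $w_1,w_2\in L^2(\mathbb R^n)$ vanish on $O$. Define a distribution $\psi$ on $O$ by*
$$\langle\psi,\phi\rangle=(w_1,L_1^s\phi)-(w_2,L_2^s\phi).$$
*If $(\lambda-\Delta)\psi=0$ in $O$ for some $\lambda>0$, then $\psi=0$, and $e^{-tL_1}w_1=e^{-tL_2}w_2$ in $O$ for all $t>0$.*

*Proof.* For $\phi\in C_c^\infty(O)$ put
$$E_\phi(t)=(w_1,e^{-tL_1}\phi)-(w_2,e^{-tL_2}\phi).$$
Since $L_j\phi=-\Delta\phi$, we have $E_\phi'=E_{\Delta\phi}$.

The Davies–Gaffney estimate [Da], valid for measurable conductivities, states that $|(w,e^{-tL_j}\phi)|\le e^{-cd^2/t}\|w\|\|\phi\|$, where $d$ is the distance between the supports. Hence $|E_\phi^{(m)}(t)|\le C_me^{-c'/t}$ for all $t>0$ and $m\ge0$, with $c'>0$. The formula $L^s\phi=\Gamma(-s)^{-1}\int_0^\infty(e^{-tL}\phi-\phi)t^{-1-s}dt$ gives
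$$\langle\psi,\phi\rangle=\frac1{\Gamma(-s)}\int_0^\infty E_\phi(t)\,t^{-1-s}dt.\tag{3}$$

Put $H=\lambda E_\phi-E_\phi'$. Applying (3) to $(\lambda-\Delta)\Delta^m\phi$ gives $\int_0^\infty H^{(m)}t^{-1-s}dt=0$. Integrate by parts $m$ times; the bounds above remove the boundary terms. With $r=1/t$ we obtain
$$\int_0^\infty H(1/r)\,r^{s-1}\,r^m\,dr=0,\qquad m=0,1,2,\dots$$
The Laplace transform of $H(1/r)r^{s-1}$ is holomorphic in $\operatorname{Re}z>-c'$, and all its derivatives vanish at $0$. So $H=0$. (At $z=y^2/4$ this transform is a constant times $y^{-2s}$ times the difference of the two Caffarelli–Silvestre extensions, tested against $(\lambda-\Delta)\phi$.)

Thus $E_\phi'=\lambda E_\phi$. Since $E_\phi(0)=0$, we get $E_\phi=0$. By (3), $\psi=0$. ∎

**(1) implies (2).** Shrinking $W_1$ and $W_2$, we may assume that they are disjoint. Fix $\lambda>0$ and write $R_j=(L_j+\lambda)^{-1}$. Let $\mathcal B_j$ be the form for $(A_j,q_j)$, and let $u_j$ be the solution with exterior value $f\in C_c^\infty(W_1)$.

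The functions $u_j$ vanish on $W_2$. By (1), Lemma 4 applies there with $\psi=0$. Integrating its conclusion against $e^{-\lambda t}$ gives $R_1u_1=R_2u_2$ on $W_2$. Fix $g\in C_c^\infty(W_2)$ and set $v_j=R_jg$. Then
$$(u_1,v_1)=(u_2,v_2).\tag{4}$$

Let $w_j\in\widetilde H^s$ solve the adjoint problem $\mathcal B_j(w_j,\phi)=(v_j,\phi)$ for all $\phi\in\widetilde H^s$. It does not depend on $f$. Since $\mathcal B_j(w_j,u_j)=0$,
$$(v_j,u_j-f)=\mathcal B_j(w_j,u_j-f)=-(w_j,L_j^sf).\tag{5}$$
By (4) and (5),
$$(w_1,L_1^sf)-(w_2,L_2^sf)=(v_1-v_2,f)\qquad\text{for all }f\in C_c^\infty(W_1).$$

Now $(\lambda-\Delta)(v_1-v_2)=0$ in $\Omega_e$. Lemma 4 on $W_1$ therefore gives $v_1=v_2$ on $W_1$, and analyticity extends this to $\Omega_e$.

For $f\in L^2(\Omega_e)$, symmetry of $R_j$ now gives $R_1f=R_2f$ on $W_2$. This difference is also annihilated by $\lambda-\Delta$ in $\Omega_e$, so it vanishes on $\Omega_e$. This proves (2).

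**The converse.** Let $\mathcal C_j$ be the closed span of $\{e^{-tL_j}g:t\ge0,\ g\in L^2(\Omega_e)\}$. It reduces $L_j$, and the elements of $\mathcal C_j^\perp$ vanish on $\Omega_e$.

By (2) and uniqueness for the Laplace transform, $(e^{-tL_1}f,g)=(e^{-tL_2}f,g)$ for $f,g\in L^2(\Omega_e)$. So $e^{-tL_1}g\mapsto e^{-tL_2}g$ extends to a unitary $T:\mathcal C_1\to\mathcal C_2$ that intertwines the operators. It fixes $L^2(\Omega_e)$, and hence $Tu=u$ on $\Omega_e$ for all $u\in\mathcal C_1$.

Take $q_1=q_2=0$ and $f\in C_c^\infty(\Omega_e)$. The component $u^\perp$ of $u_1$ in $\mathcal C_1^\perp$ lies in $\widetilde H^s$. Therefore $0=\mathcal B_1(u_1,u^\perp)=\|L_1^{s/2}u^\perp\|^2$, and $u_1\in\mathcal C_1$. It follows that $Tu_1\in f+\widetilde H^s$ and $\mathcal B_2(Tu_1,Tu_1)=\mathcal B_1(u_1,u_1)$.

The number $\langle\Lambda^s_{A_j,0}f,f\rangle$ is the minimum of $\mathcal B_j(u,u)$ over $f+\widetilde H^s$. Thus $\langle\Lambda^s_{A_2,0}f,f\rangle\le\langle\Lambda^s_{A_1,0}f,f\rangle$. Exchange the indices and polarize. ∎

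**Corollary 5.** *Assume (2). Let $B\supset\overline\Omega$ be an open ball and $\lambda>0$. If $u_1\in H^1(B)$ solves $(L_1+\lambda)u_1=0$, then there is a solution $u_2\in H^1(B)$ of $(L_2+\lambda)u_2=0$ with $u_2=u_1$ on $B\setminus\overline\Omega$.*

*Proof.* Take $\chi\in C_c^\infty(B)$ equal to $1$ near $\overline\Omega$. Then $g=(L_1+\lambda)(\chi u_1)$ lies in $C_c^\infty(\Omega_e)$, and $R_1g=\chi u_1$. The function $u_2=R_2g+(1-\chi)u_1$ has the required properties. ∎

## 3. Proof of Theorem 2

We use two published results in the plane.

* [ALP, Theorem 1]. If two conductivities on a disc $B$ have the same classical DN map, then one is the push-forward of the other by a quasiconformal homeomorphism of $\overline B$ that fixes $\partial B$ pointwise.
* [Al]. For a conductivity $A$ and a constant $\lambda$, a solution of $L_Au=\lambda u$ in $\mathbb R^2$ that vanishes on a nonempty open set vanishes identically.

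The "if" part was noted in the introduction. Assume (1), and take a disc $B\supset\overline\Omega$.

**Step 1: the change of variables.** By Corollary 5, the classical DN maps of $L_j+\lambda$ on $B$ agree for $\lambda>0$. By continuity they agree for $\lambda=0$. Hence $A_2=F_*A_1$ for a quasiconformal $F$, which we extend by the identity outside $B$.

On $\Omega_e\cap F^{-1}(\Omega_e)$ we have $DF\,DF^T=(\det DF)I$, so $F$ is holomorphic there. By the identity theorem, the interior of $\{x\in\Omega_e:F(x)=x\}$ is closed in $\Omega_e$. It is nonempty, so $F$ fixes $\Omega_e$.

**Step 2: $F$ preserves area.** Let $h_j$ solve $(L_j+1)h_j=0$ in $B$ with $h_j=1$ on $\partial B$. These functions are continuous on $\overline B$, and positive by the maximum principle and Harnack's inequality. They agree near $\partial B$ by Corollary 5.

Let $u_j$ solve the same equations with a common smooth boundary value. They are bounded and agree near $\partial B$. Moreover,
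$$\operatorname{div}\big(h_j^2A_j\nabla(u_j/h_j)\big)=\operatorname{div}\big(A_j(h_j\nabla u_j-u_j\nabla h_j)\big)=0.$$
So $h_1^2A_1$ and $h_2^2A_2$ have the same classical DN map. Thus $h_2^2A_2=\widetilde F_*(h_1^2A_1)$ for a quasiconformal $\widetilde F$, again extended by the identity.

The map $\widetilde F\circ F^{-1}$ preserves the conformal class of $A_2$. In global isothermal coordinates for this class it is holomorphic, and it is the identity on an open set. Therefore $\widetilde F=F$, and $h_1=h_2\circ F$.

For $\phi\in C_c^\infty(B)$ we have $\phi\circ F\in H_0^1(B)$, and
$$\int_B A_1\nabla h_1\cdot\nabla(\phi\circ F)\,dx=\int_B A_2\nabla h_2\cdot\nabla\phi\,dy.$$
The equations for $h_j$ turn this into
$$\int_B h_1\,(\phi\circ F)\,dx=\int_B h_2\phi\,dy=\int_B h_1\,(\phi\circ F)\det DF\,dx.$$
Hence $\det DF=1$ almost everywhere. Quasiconformality now bounds $DF$ and $D(F^{-1})$, so $F$ is bi-Lipschitz.

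**Step 3: the potential.** After this change of variables we may assume $L_1=L_2=L$. Let $\mathcal C$ be the space from Section 2. The elements of $\mathcal C^\perp$ are supported in $\overline\Omega$, so $(L+1)^{-1}$ is compact on $\mathcal C^\perp$. If $\mathcal C^\perp\neq0$, it contains a compactly supported eigenfunction, contrary to [Al]. So $\mathcal C^\perp=0$.

Suppose $w\in\widetilde H^s$ and $L^sw=0$ on a nonempty open set $O\subset\Omega_e$. Lemma 4, with $w_2=0$, shows that $(L+\lambda)^{-1}w$ vanishes on $O$ for all $\lambda>0$. By analyticity it vanishes on $\Omega_e$. Hence $w\in\mathcal C^\perp$, and $w=0$.

Apply this to $u_1-u_2$ on $W_2$. We get $u_1=u_2$, so $(q_1-q_2)u_1=0$ in $\Omega$ for every $f\in C_c^\infty(W_1)$.

Let $w\in\widetilde H^s$ solve $\mathcal B_1(w,\phi)=\int_\Omega(q_1-q_2)\phi\,dx$ for all $\phi\in\widetilde H^s$. As in (5),
$$(w,L^sf)=-\int_\Omega(q_1-q_2)u_1\,dx=0\qquad\text{for all }f\in C_c^\infty(W_1).$$
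Thus $w=0$, and $q_1=q_2$. ∎

## 4. A symmetry that is invisible from outside

In this section $n=3$, $B_r=\{|x|<r\}$, and $\tau(x)=(x_1,x_2,-x_3)$. Let $\mathcal D$ be the algebra $H^1(\mathbb R^3)\cap C_c(\mathbb R^3)$.

**Proposition 6.** *There are a conductivity $A$ equal to $I$ outside $B_3$, an orthogonal projection $P$ on $L^2(\mathbb R^3)$, and a compact set $K\subset B_1\cap\{x_3>0\}$ with the following properties.*

1. *$P$ is bounded on $H^1$, maps $\mathcal D$ into $\mathcal D$, and satisfies $\mathcal E_A(Pu,v)=\mathcal E_A(u,Pv)$.*
2. *For every $u$, $Pu=0$ outside $B_3$ and $\int Pu\,dx=0$.*
3. *For $u\in\mathcal D$, $Pu=\frac12(u-u\circ\tau)$ on $K\cup\tau K$.*
4. *There is a bounded vector field $X$ on $B_1$, nonzero almost everywhere, such that $X\cdot\nabla Pu=0$ for all $u\in H^1$.*
5. *$K$ carries a probability measure $\mu$ with $\mu(B(x,r))\le Cr^d$ for all $x$ and $r$, where $d>2$.*

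We define $A$ and $P$ first on $B_1$ and then on shells accumulating at $\partial B_3$. Until the last paragraph of the section, $u$ and $v$ are compactly supported Lipschitz functions.

### 4.1. The inner ball

Let $\mathrm{Rot}_\alpha$ denote rotation through the angle $\alpha$ about the $x_3$-axis.

**Lemma 7.** *There are a compact null set $K_0\subset B_1$ and a continuous circle action $\gamma_\alpha$ on $\mathbb R^3$ by volume-preserving, uniformly bi-Lipschitz maps, such that:*

* *$\gamma_\alpha=\mathrm{Rot}_\alpha$ outside a compact subset of $B_1$;*
* *the action fixes $K_0$ pointwise, is smooth off $K_0$, and has a bounded generator that is nonzero almost everywhere;*
* *$K_0$ carries a measure as in property 5.*

*Proof.* Divide $[-\frac12,\frac12]^3$ into $1000$ equal cubes with centres $c_i$. Put $S_i(x)=c_i+x/30$. The balls $D_i=S_i(\overline B_1)$ are disjoint and lie in $B_1$. Call the sets $S_{i_1}\cdots S_{i_k}(\overline B_1)$ the balls of level $k$, and let $K_0$ be the set of points lying in a ball of every level.

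The set $K_0$ is null because $1000<30^3$. Give each ball of level $k$ mass $1000^{-k}$. By comparing volumes, a ball of radius $30^{-k}$ meets at most $27$ balls of level $k$. So property 5 holds with $d=\log1000/\log30>2$.

Choose a diffeomorphism $\Psi$, compactly supported in $B_1$, which near each $D_i$ is a dilation followed by a translation and sends $c_i$ to the $x_3$-axis. To obtain it, shrink the balls and then move them one at a time, using flows of compactly supported vector fields. The smooth action $\gamma'_\alpha=\Psi^{-1}\mathrm{Rot}_\alpha\Psi$ satisfies
$$\gamma'_\alpha=\mathrm{Rot}_\alpha\ \text{ near }\mathbb R^3\setminus B_1,\qquad \gamma'_\alpha=S_i\mathrm{Rot}_\alpha S_i^{-1}\ \text{ near }D_i.\tag{6}$$

It preserves the connected open set $D=B_1\setminus\bigcup D_i$ and the volume form $\omega=\frac1{2\pi}\int_0^{2\pi}(\gamma'_\alpha)^*dx\,d\alpha$. The form $\omega-dx$ has compact support in $D$ and integral zero, so it has a compactly supported primitive in $D$. Moser's flow [Mo] gives a diffeomorphism $\Theta$, compactly supported in $D$, with $\Theta^*dx=\omega$. Then $\gamma^1_\alpha=\Theta\gamma'_\alpha\Theta^{-1}$ preserves $dx$ and still satisfies (6).

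Define recursively
$$\gamma_\alpha^{k+1}=S_i\gamma_\alpha^kS_i^{-1}\ \text{ on }D_i,\qquad\gamma_\alpha^{k+1}=\gamma_\alpha^1\ \text{ elsewhere}.$$
By (6), these are smooth volume-preserving actions. Conjugation by $S_i$ does not change derivative bounds, so they are uniformly Lipschitz.

The actions $\gamma^l$, $l\ge k$, agree outside the balls of level $k$ and preserve each of these balls. They therefore converge uniformly to a volume-preserving, uniformly Lipschitz action $\gamma$ that fixes $K_0$ and is smooth off $K_0$. The inverse of $\gamma_\alpha$ is $\gamma_{-\alpha}$.

On $B_1\setminus K_0$ the generator consists of countably many contracted copies of pieces of the generator of $\gamma^1$. That field is bounded on $B_1$ and vanishes only on a smooth curve. ∎

Place a scaled copy of this action in the ball of radius $\frac14$ centred at $(0,0,\frac12)$. Place its conjugate by $\tau$ in the mirror ball, and use $\mathrm{Rot}_\alpha$ elsewhere. Let $K$ be the upper copy of $K_0$, and let $X$ be the generator of the resulting action.

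This action commutes with $\tau$. So the group $G=S^1\times\{1,\tau\}$ acts on $\overline B_1$ by volume-preserving, uniformly bi-Lipschitz maps. Let $dg$ be normalized Haar measure, and let $\chi:G\to\{\pm1\}$ be the character with kernel $S^1$. On $\overline B_1$ set
$$A=\int_Gg_*I\,dg,\qquad Pu=\int_G\chi(g)\,u\circ g\,dg.$$

Then $A$ is a conductivity, and its energy on $B_1$ is $G$-invariant. Hence $P^2=P$, and $P$ is symmetric both for the $L^2(B_1)$ product and for this energy. It preserves Lipschitz functions.

Properties 3 and 4 hold for Lipschitz $u$, because the circle fixes $K\cup\tau K$ and $Pu$ is circle invariant. On $\partial B_1$ the action is the standard one. There $P$ is the orthogonal projection of $L^2(S^2)$ onto the odd functions of latitude.

### 4.2. Coordinates on the shells

For $0\le t\le1$ put
$$\ell_t(\xi)=(1-t)\frac\pi2\cos\frac{\pi\xi}2+t,\qquad Q_t=\{(\xi,\eta):|\xi|\le1,\ |\eta|\le\ell_t(\xi)\}.$$
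Each $Q_t$ is convex with area $4$, and $Q_1=[-1,1]^2$.

**Lemma 8.** *There are area-preserving homeomorphisms $M_t:Q_0\to Q_t$ and $J_t:Q_1\to Q_1$, $0\le t\le1$, such that*
$$M_0=\mathrm{id},\qquad J_0=\mathrm{id},\qquad J_1(\xi,\eta)=(\eta,-\xi),$$
*and the maps $(t,z)\mapsto(t,M_tz)$ and $(t,z)\mapsto(t,J_tz)$ are bi-Lipschitz.*

*Proof.* Write $Q_t=\{\varrho e^{i\phi}:0\le\varrho\le R(t,\phi)\}$. These convex sets lie between the discs of radii $\frac12$ and $2$, and the Hausdorff distance between $Q_t$ and $Q_{t'}$ is at most $|t-t'|$. So $R$ is Lipschitz in $(t,\phi)$. Also $\int_0^{2\pi}R^2d\phi=8$. Define
$$\Xi_t(\varrho e^{i\phi})=\frac{\varrho}{R(t,\phi)}\exp\Big(\frac{i\pi}4\int_0^\phi R(t,\phi')^2d\phi'\Big).$$
This maps $Q_t$ onto the closed unit disc with constant Jacobian $\pi/4$.

The new angle is Lipschitz in $(t,\phi)$, and its $\phi$-derivative is bounded below. Thus $\Xi_t$ and $\Xi_t^{-1}$ are homogeneous of degree one and jointly Lipschitz in $(t,z)$ on bounded sets. Since $R(1,\cdot)$ has period $\pi/2$, the map $\Xi_1$ commutes with rotation through $\pi/2$. Take $M_t=\Xi_t^{-1}\Xi_0$ and $J_t=\Xi_1^{-1}e^{-i\pi t/2}\Xi_1$. ∎

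Define $\Sigma:S^2\to Q_0$ by
$$\Sigma(\pm\cos\beta\cos\phi,\ \cos\beta\sin\phi,\ \sin\beta)=(2\beta/\pi,\ \phi\cos\beta),\qquad|\beta|,|\phi|\le\pi/2.$$
It is continuous and maps each closed hemisphere $\{\pm\omega_1\ge0\}$ bijectively onto $Q_0$, with $d\omega=\frac\pi2d\xi\,d\eta$.

It is bi-Lipschitz on each hemisphere. Indeed, the round metric is $d\beta^2+(d\eta+\phi\sin\beta\,d\beta)^2$, which is comparable to $d\xi^2+d\eta^2$, and both the hemisphere and $Q_0$ are convex.

Write $M_1\Sigma=(a,b):S^2\to[-1,1]^2$. Let $V(x)=1-2|x|$ be the tent map of $[-1,1]$. Its iterate $V^j$ maps each of $2^j$ equal subintervals affinely onto $[-1,1]$. For $k\ge1$ put
$$a_k=V^{k-1}\circ a\quad(k\text{ odd}),\qquad a_k=V^{k-1}\circ b\quad(k\text{ even}).$$

For $k\ge0$ let $r_k=3-2^{1-k}$ and $Y_k=\{r_k\le|x|\le r_{k+1}\}$. For $x=r\omega\in Y_k$ put $t=2^k(r-r_k)\in[0,1]$. Define continuous functions $\xi,\eta$ on $Y_k$ by
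$$(\xi,\eta)=\begin{cases}M_t\Sigma(\omega),&k=0,\\ J_t\big(a_k(\omega),a_{k+1}(\omega)\big),&k\ge1.\end{cases}$$
Put $\ell(r,\xi)=\ell_{r-1}(\xi)$ if $k=0$, and $\ell=1$ if $k\ge1$. In both cases $\ell$ is Lipschitz and even in $\xi$.

We divide $S^2$ into $m_k$ closed *tiles*, which overlap in null sets. For $k=0$ these are the two hemispheres. For $k\ge1$, the square $[-1,1]^2$ splits into $2^{k-1}\cdot2^k$ equal rectangles. On each of them, $(a,b)\mapsto(a_k,a_{k+1})$ is an affine bijection onto the square, with stretching factors $2^{k-1}$ and $2^k$. The tiles are the preimages of these rectangles in each hemisphere, so $m_k=4^k$.

A *cell* is the part of $Y_k$ lying over a tile. Lemma 8 gives the following facts.

* **(F1)** The coordinates $(r,\xi,\eta)$ map each cell homeomorphically onto $\{r_k\le r\le r_{k+1},\ |\xi|\le1,\ |\eta|\le\ell\}$. The rescaled map $x\mapsto(r,2^{-k}\xi,2^{-k}\eta)$ is bi-Lipschitz on the cell, with a constant independent of $k$ and of the cell.
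* **(F2)** For each fixed $r\in[r_k,r_{k+1}]$, we have $d\omega=(\pi/m_k)\,d\xi\,d\eta$ on every tile.
* **(F3)** The definitions of $\xi$ on $Y_k$ and $Y_{k+1}$ agree on their common sphere, where both equal $a_{k+1}$. On $\partial B_1$, $\xi=2\beta/\pi$.

For the uniformity in (F1), note that $x\mapsto(t,a_k,a_{k+1})$ stretches all distances in a cell by a factor comparable to $2^k$. It is followed by the fixed bi-Lipschitz map $(t,z)\mapsto(t,J_tz)$.

### 4.3. The conductivity and the projection on the shells

On each cell write $\eta=\sigma\ell$ with $|\sigma|\le1$, and use the coordinates $(r,\xi,\sigma)$. By (F2),
$$dx=\frac{\pi}{m_k}\,r^2\ell\,dr\,d\xi\,d\sigma.$$
Define $A$ almost everywhere on the cell by
$$A\nabla u\cdot\nabla v=\partial_ru\,\partial_rv+4^k\,\partial_\xi u\,\partial_\xi v+4^k\ell^{-2}\,\partial_\sigma u\,\partial_\sigma v.\tag{7}$$

In the coordinates $(r,\xi,\eta)$, the three vector fields in (7) are
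$$\partial_r+\sigma(\partial_r\ell)\partial_\eta,\qquad2^k\big(\partial_\xi+\sigma(\partial_\xi\ell)\partial_\eta\big),\qquad2^k\partial_\eta.$$
The derivatives of $\ell$ are bounded for $k=0$ and vanish for $k\ge1$. By (F1), $C^{-1}I\le A\le CI$ with $C$ independent of $k$. Set $A=I$ outside $B_3$.

Let $u_C(r,\xi,\sigma)$ be the expression of $u$ on the cell $C$. It is Lipschitz on $[r_k,r_{k+1}]\times[-1,1]^2$. Summing over the cells of $Y_k$, define
$$\bar u(r,\xi)=\frac1{2m_k}\sum_C\int_{-1}^1u_C(r,\xi,\sigma)\,d\sigma,\qquad u^-(r,\xi)=\frac{\bar u(r,\xi)-\bar u(r,-\xi)}2.$$
Set
$$Pu(x)=u^-(|x|,\xi(x))\ \text{ on }Y_k,\qquad Pu=0\ \text{ outside }B_3.$$

**The definitions agree on the interfaces.** Fix $r\in[r_k,r_{k+1}]$. For a bounded odd function $f$, (F2) and the evenness of $\ell$ give
$$\int_{S^2}f(\xi)\,u\,d\omega=2\pi\int_{-1}^1f\,\bar u\,\ell\,d\xi=2\pi\int_{-1}^1f\,u^-\ell\,d\xi=\int_{S^2}f(\xi)\,Pu\,d\omega.$$
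So on each sphere, $P$ is the orthogonal projection of $L^2(S^2)$ onto the odd functions of $\xi$.

This description involves only $\xi$. By (F3), the definitions of $Pu$ from the two sides of each sphere $\{r=r_k\}$ agree almost everywhere on it. This includes $r_0=1$. Both are continuous, so they agree everywhere on it.

**$Pu$ is Lipschitz.** By (F1),
$$|\partial_ru_C|\le C\operatorname{Lip}(u),\qquad|\partial_\xi u_C|\le C2^{-k}\operatorname{Lip}(u).$$
The same bounds hold for $u^-$. Hence $Pu$ is Lipschitz on each cell with a uniform constant. Since $u^-$ is odd in $\xi$, we also have
$$|Pu|\le C2^{-k}\operatorname{Lip}(u)\quad\text{on }Y_k.$$
The cells are locally finite in $B_3$, and $Pu$ is continuous there. So $Pu$ is Lipschitz on $B_3$ and tends to zero at $\partial B_3$. It is therefore Lipschitz on $\mathbb R^3$.

**$P$ is symmetric for the energy.** The function $Pu$ has the same expression $u^-$ on every cell of $Y_k$, and this expression does not depend on $\sigma$. By (7),
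$$\int_{Y_k}A\nabla Pu\cdot\nabla v\,dx=2\pi\iint\big(\partial_ru^-\,\partial_r\bar v+4^k\,\partial_\xi u^-\,\partial_\xi\bar v\big)\,r^2\ell\,dr\,d\xi.$$
Since $\ell$ is even in $\xi$, we may replace $\bar v$ by $v^-$. The result is symmetric in $u$ and $v$. Summing over $k$ and adding $B_1$ gives $\mathcal E_A(Pu,v)=\mathcal E_A(u,Pv)$.

**End of the proof of Proposition 6.** On compactly supported Lipschitz functions, $P^2=P$, and $P$ is symmetric for both $(\cdot,\cdot)$ and $\mathcal E_A$. It is therefore a contraction for both, and extends to $L^2$ and to $H^1$. Its definition also gives $\|Pu\|_\infty\le\|u\|_\infty$.

Mollifications of $u\in\mathcal D$ converge uniformly and in $H^1$. This gives properties 1 and 3, and property 4 extends to $H^1$ by density. Since $P$ annihilates functions that are constant on $\overline B_3$, symmetry gives $\int Pu\,dx=0$, which completes property 2. Property 5 comes from Lemma 7. ∎

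## 5. Proof of Theorem 1

Let $Z\subset\mathbb R^n$ be compact. Write $A\sim_ZA'$ if $A=A'=I$ outside $Z$ and there is a unitary $T$ on $L^2(\mathbb R^n)$ such that
$$TH^1=H^1,\qquad\mathcal E_{A'}(Tu,Tv)=\mathcal E_A(u,v),\qquad Tu=u\text{ outside }Z\text{ for all }u.\tag{8}$$
By unitarity, $T$ fixes every function that vanishes on $Z$. So $T$ acts on functions defined on any open neighbourhood of $Z$, and preserves the $L^2$ norm and the energy on that neighbourhood.

**Proposition 9.** *For every $p>0$ there are conductivities $A_+\sim_{\overline B_4}A_-$ on $\mathbb R^3$ with*
$$\int_{B_4}(\det A_+)^p\,dx>\int_{B_4}(\det A_-)^p\,dx.$$

*Proof.* Take $A,P,K,X,\mu$ from Proposition 6.

**Step 1: a compactly supported potential.** Let $\nu=\mu-\tau_*\mu$. This measure is nonzero, and $\tau_*\nu=-\nu$. Since $d>2$, the field
$$\mathbf F(x)=\frac1{4\pi}\int\frac{x-y}{|x-y|^3}\,d\nu(y)$$
is bounded. It satisfies $\operatorname{div}\mathbf F=\nu$. Hence there is a unique $w\in H_0^1(B_4)$ with $L_Aw=\nu$ in $B_4$. By the De Giorgi–Nash theorem [GT, Theorem 8.24], $w$ is locally Hölder continuous.

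For $\phi\in C_c^\infty(B_4)$, properties 1–3 give
$$\mathcal E_A(Pw,\phi)=\mathcal E_A(w,P\phi)=\int P\phi\,d\nu=\int\phi\,d\nu.$$
By uniqueness, $w=Pw$. Consequently $w$ is Hölder continuous on $\mathbb R^3$, vanishes outside $B_3$, and has integral zero. Also $w\circ\tau=-w$ on $K\cup\tau K$, and
$$\mathcal E_A(w,\phi)=\int\phi\,d\nu\qquad\text{for all }\phi\in\mathcal D.\tag{9}$$

Since $2\int w\,d\mu=\mathcal E_A(w,w)>0$, there is a ball $O\subset B_1$ on which $w\ge c>0$. For $N>0$, to be chosen last, put
$$A_N=A+N\,1_O\,X\otimes X.$$
By property 4, $\mathcal E_{A_N}(Pu,v)=\mathcal E_A(Pu,v)$. So (9) holds for $A_N$ with the same $w$, and $P$ is symmetric for $\mathcal E_{A_N}$.

Thus $U=I-2P$ is a unitary involution that preserves $\mathcal E_{A_N}$ and $\mathcal D$. For $u\in\mathcal D$ it satisfies
$$Uu=u\ \text{ outside }B_3,\qquad Uu=u\circ\tau\ \text{ on }K\cup\tau K.\tag{10}$$

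**Step 2: two Liouville transformations.** Choose $\zeta\in C_c^\infty(B_4\setminus\overline B_3)$ with $\int\zeta\,dx=\int w^2dx$. Fix $\varepsilon>0$ so small that
$$h_\pm=1\pm\varepsilon w,\qquad\rho_\pm=h_\pm^2-\varepsilon^2\zeta$$
are all at least $\frac12$. These functions do not depend on $N$, and $\int_{B_4}\rho_\pm\,dx=|B_4|$.

Multiplication by $h_\pm$ is a bijection of $\mathcal D$. For $\phi\in\mathcal D$ and $h=h_\pm$, the product rule gives
$$h^2A_N\nabla\phi\cdot\nabla\phi=A_N\nabla(h\phi)\cdot\nabla(h\phi)-A_N\nabla h\cdot\nabla(h\phi^2).$$
Integrating and using (9), we obtain, for $u\in\mathcal D$,
$$\mathcal E_{h_\pm^2A_N}\Big(\frac u{h_\pm},\frac u{h_\pm}\Big)=\mathcal E_{A_N}(u,u)\mp\varepsilon\int\frac{u^2}{h_\pm}\,d\nu.\tag{11}$$

On the support of $\nu$ we have $h_-=h_+\circ\tau$. By (10),
$$\int\frac{(Uu)^2}{h_-}\,d\nu=\int\Big(\frac{u^2}{h_+}\Big)\circ\tau\,d\nu=-\int\frac{u^2}{h_+}\,d\nu.\tag{12}$$

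Define $T_0\phi=h_-^{-1}U(h_+\phi)$. By (11) and (12),
$$\mathcal E_{h_-^2A_N}(T_0\phi,T_0\phi)=\mathcal E_{h_+^2A_N}(\phi,\phi),\qquad\phi\in\mathcal D.\tag{13}$$

The map $T_0$ is unitary from $L^2(h_+^2dx)$ onto $L^2(h_-^2dx)$. Also $T_0\phi=\phi$ outside $B_3$, where $\zeta$ is supported. So $T_0$ is unitary from $L^2(\rho_+dx)$ onto $L^2(\rho_-dx)$.

It maps $\mathcal D$ onto $\mathcal D$, which is dense in $H^1$. Hence it is an isomorphism of $H^1$, and (13) holds on $H^1$.

**Step 3: removing the densities.** We use the theorem of Dacorogna and Moser [DM, Theorem 1]. It says that a positive Hölder function with mean one on a closed ball is the Jacobian determinant of a $C^1$ diffeomorphism of that ball fixing the boundary pointwise.

Let $\Phi_\pm$ be such diffeomorphisms of $\overline B_4$ with $\det D\Phi_\pm=\rho_\pm$. Extended by the identity, they are bi-Lipschitz on $\mathbb R^3$. Set
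$$A_\pm=(\Phi_\pm)_*(h_\pm^2A_N).$$
The map $u\mapsto u\circ\Phi_\pm$ is unitary from $L^2(dx)$ onto $L^2(\rho_\pm dx)$, and carries $\mathcal E_{A_\pm}$ to $\mathcal E_{h_\pm^2A_N}$. Therefore
$$Tu=\big(T_0(u\circ\Phi_+)\big)\circ\Phi_-^{-1}$$
satisfies (8), and $A_+\sim_{\overline B_4}A_-$.

**Step 4: the determinants.** We have $(\det A_\pm)\circ\Phi_\pm=h_\pm^6\rho_\pm^{-1}\det A_N$. On $B_3$ we have $\rho_\pm=h_\pm^2$. Outside $B_3$ we have $h_\pm=1$ and $\rho_+=\rho_-$. Changing variables gives
$$\int_{B_4}(\det A_+)^p\,dx-\int_{B_4}(\det A_-)^p\,dx=\int_{B_3}\big(h_+^{4p+2}-h_-^{4p+2}\big)(\det A_N)^p\,dx.$$

The integral over $B_3\setminus O$ does not depend on $N$. On $O$ the first factor has a positive lower bound, and
$$\det A_N=(1+N\,A^{-1}X\cdot X)\det A$$
increases to $\infty$ almost everywhere as $N\to\infty$. So the difference is positive for large $N$. ∎

**Higher dimensions.** Take $p=1/(n-2)$ in Proposition 9. For $n=3$ put $\widehat A_\pm=A_\pm$. For $n\ge4$ use the smooth embedding
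$$\iota:\overline B_5\times S^{n-3}\to\mathbb R^n,\qquad\iota(x,\omega)=\big(x_1,\ x_2,\ (x_3+6)^{1/(n-2)}\omega\big),$$
where $B_5\subset\mathbb R^3$. Its Jacobian is the constant $1/(n-2)$. Let $Z$ be its image. Set $\widehat A_\pm=I$ outside $Z$, and define $\widehat A_\pm$ on $Z$ by
$$(\widehat A_\pm\nabla u\cdot\nabla u)\circ\iota=A_\pm\nabla_x(u\circ\iota)\cdot\nabla_x(u\circ\iota)+|\nabla_\omega(u\circ\iota)|^2.$$

Apply $T$ in the variable $x$ for each $\omega$, and use the identity outside $Z$. This operator is unitary, commutes with $\nabla_\omega$, and changes nothing near $\partial Z$. It therefore satisfies (8), and $\widehat A_+\sim_Z\widehat A_-$.

Moreover $(\det\widehat A_\pm)\circ\iota=(n-2)^{-2}\det A_\pm$. So in every dimension $n\geq3$,
$$\int_{\mathbb R^n}\big[(\det\widehat A_+)^{1/(n-2)}-(\det\widehat A_-)^{1/(n-2)}\big]dx>0.\tag{14}$$
After a dilation we may assume that $\widehat A_+\sim_Z\widehat A_-$ with $Z$ inside the open unit ball of $\mathbb R^n$.

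**The family.** Choose disjoint balls $O_k=B(z_k,\delta2^{-k})$, $k\ge1$, inside a compact set $Z'\subset\Omega$. For $\kappa\in\{+,-\}^{\mathbb N}$ put
$$A_\kappa(x)=\widehat A_{\kappa_k}\Big(\frac{x-z_k}{\delta2^{-k}}\Big)\ \text{ on }O_k,\qquad A_\kappa=I\ \text{ elsewhere}.$$
These conductivities have common ellipticity bounds. By (14), there are constants $c_0$ and $c_1>0$ with
$$\int_\Omega(\det A_\kappa)^{1/(n-2)}dx=c_0+c_1\sum_{k:\,\kappa_k=+}2^{-kn}.$$
Since $2^n>2$, this is an injective function of $\kappa$. This proves (c).

Fix $\kappa$ and $\kappa'$. On $O_k$ let $T_k$ be the rescaled unitary, its inverse, or the identity, as needed to pass from $\kappa_k$ to $\kappa'_k$. It preserves the $L^2$ norm and the energy on $O_k$. So for $u\in H^1(\mathbb R^n)$,
$$T_ku-u\in H_0^1(O_k),\qquad\|T_ku-u\|_{H^1}\le C\|u\|_{H^1(O_k)},$$
with $C$ independent of $k$.

Hence the series in $Tu=u+\sum_k(T_ku-u)$ converges in $H^1$, and the same holds for the inverse. This $T$ satisfies (8), so $A_\kappa\sim_{Z'}A_{\kappa'}$.

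By (8), $T$ intertwines $L_{A_\kappa}$ and $L_{A_{\kappa'}}$ and fixes $L^2(\Omega_e)$. Thus (2) holds, and Theorem 3 gives (a).

Finally, $T$ is unitary on $L^2(\Omega)$ and maps $H^1(\Omega)$ and $H_0^1(\Omega)$ onto themselves. It intertwines the energies and changes no function near $\partial\Omega$. So it maps weak solutions at each frequency bijectively to weak solutions with the same Cauchy data. It also maps an orthonormal Dirichlet eigenbasis to one with the same eigenvalues. This proves (b). ∎
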